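\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{A sharp conformally invariant characterization of $S^4$, $\RP^4$ and $\CP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed four-manifold with positive Yamabe invariant and $\int|W|^2<\frac{64}{3}\pi^2\chi$ is diffeomorphic to $S^4$, $\RP^4$ or $\CP^2$. This proves a conjecture of Chang, Gursky and Zhang. The constant is optimal, and we describe the case of equality. The main step is a sharp lower bound for the self-dual Weyl energy of a Bach-flat metric.
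\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

How much Weyl curvature can a four-manifold of positive scalar curvature carry before we lose control of its smooth structure? The first sharp answer is due to Chang, Gursky and Yang \cite{CGY2}. If $(M^4,g)$ is closed, its Yamabe invariant $Y(M^4,g)$ is positive, and
\begin{equation}\label{cgy}
\int_{M^4}|W|^2\,dvol<16\pi^2\chi(M^4),
\end{equation}
then $M^4$ is diffeomorphic to $S^4$ or $\RP^4$. They deform $g$ conformally until it satisfies the pointwise pinching condition of Margerin \cite{Ma}, to which the Ricci flow applies. The Fubini--Study metric gives equality in \eqref{cgy}.

The next familiar example is $S^2\times S^2$, for which $\int|W|^2=\frac{64}{3}\pi^2\chi$. Chang, Gursky and Zhang \cite[Conjecture 1.2]{CGZ} conjectured that $\CP^2$ is the only new oriented manifold to appear below this value. They proved this for $b_2>0$ when the constant $16$ is increased by a small, non-explicit amount. Lai \cite{La} recently removed the assumption on $b_2$, again for a small increase, and recorded the full conjecture as open. In a different direction, Chen and Zhu \cite{CZ} generalized \eqref{cgy} to a condition on the largest eigenvalues of $W^\pm$.

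In this paper we prove the conjecture, with no assumption of orientability.

\begin{thmx}\label{A}
Let $(M^4,g)$ be a smooth, closed four-manifold such that
\begin{enumerate}
\item[(i)] $Y(M^4,g)>0$, and
\item[(ii)] the Weyl tensor satisfies
\begin{equation}\label{main}
\int_{M^4}|W|^2\,dvol<\frac{64}{3}\pi^2\chi(M^4).
\end{equation}
\end{enumerate}
Then $M^4$ is diffeomorphic to $S^4$, $\RP^4$ or $\CP^2$.
\end{thmx}

\noindent\emph{Remarks.}
1. All manifolds are connected. As in \cite{CGY2}, $|W|^2=W_{ijkl}W^{ijkl}$, while $\|W\|^2=\frac14|W|^2$ is the norm of $W$ as an endomorphism of $\Lambda^2$. We write $\cW(g)=\int\|W\|^2$ and usually omit the volume form.

2. If $b_2(M^4)=0$, Theorem \ref{A} is the sphere theorem of \cite{CGY2} with $16$ replaced by $\frac{64}{3}$. The new constant is optimal even in this class, as the quotient of $S^2\times S^2$ by $(x,y)\mapsto(-x,-y)$ shows.

\smallskip
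Let $R$ be the scalar curvature, $E$ the trace-free Ricci tensor and $A=Ric-\frac16Rg$, so that $\sigma_2(A)=\frac1{24}R^2-\frac12|E|^2$. The Chern--Gauss--Bonnet and signature formulas read
\begin{equation}\label{gb}
8\pi^2\chi=\cW(g)+\int\sigma_2(A),\qquad
12\pi^2\tau=\int\|W^+\|^2-\int\|W^-\|^2 .
\end{equation}
Thus \eqref{main} says that $\cW(g)<2\int\sigma_2(A)$. In the notation of \cite{CGZ} this is $\beta<8$, whereas \eqref{cgy} is $\beta<4$.

We can also identify the borderline cases.

\begin{thmx}\label{B}
Let $(M^4,g)$ be a smooth, closed four-manifold, not diffeomorphic to $S^4$, $\RP^4$ or $\CP^2$. Suppose that $Y(M^4,g)>0$ and $\int|W|^2=\frac{64}{3}\pi^2\chi(M^4)$. Then $(M^4,g)$ is conformal to a manifold isometrically covered by either
\begin{enumerate}
\item[(1)] the product of two round $2$-spheres of equal radii, or
\item[(2)] $S^3\times S^1$ with a product metric.
\end{enumerate}
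\end{thmx}

Our proofs do not pass through a pointwise pinching condition. Instead we decrease $\cW$ as far as possible, which leads to its critical points, the \emph{Bach-flat} metrics. The central result is the following gap theorem.

\begin{thmx}\label{C}
Let $(M^4,g)$ be closed, oriented and Bach-flat, with $Y(M^4,g)>0$. If $W^+\not\equiv0$, then
\begin{equation}\label{gap}
\int_{M^4}|W^+|^2\,dvol\ge\frac{16}{3}\pi^2\bigl(2\chi(M^4)+3\tau(M^4)\bigr).
\end{equation}
Equality holds if and only if $g$ is conformal to an Einstein metric which, on $M^4$ or on a double cover, is K\"ahler with the given orientation.
\end{thmx}

By \eqref{gb}, inequality \eqref{gap} is equivalent to
\begin{equation}\label{gap2}
\int\|W^+\|^2\ge\int\sigma_2(A).
\end{equation}
Gursky proved it for metrics with $Y>0$ in two other situations: when $b_2^+>0$ \cite{Gu1}, and when $W^+$ is harmonic and non-zero \cite{Gu3}. Gap theorems for Bach-flat metrics under more restrictive hypotheses appear in \cite{CQY,CC,Zh}. Since Theorem \ref{C} involves only half of the Weyl tensor, we also obtain a one-sided classification.

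\begin{thmx}\label{D}
Let $(M^4,g)$ be closed and oriented, with $Y(M^4,g)>0$ and $b_2(M^4)\le1$. If \eqref{gap} fails, then $M^4$ is diffeomorphic to $S^4$ or $\overline{\CP}{}^2$.
\end{thmx}

When $b_2=1$, this reaches $\beta<20$. Without the assumption on $b_2$, failure of \eqref{gap} leaves two more cases, $b_2=2$ and $b_2=3$. We do not determine the smooth structure in those cases, where our method would have to deal with orbifold limits.

Several ideas come from earlier work. We learned from Gover and Gursky \cite{GG}, who study obstructions for anti-self-dual metrics, to combine a higher order Weitzenb\"ock formula with a conformal factor solving a fourth order equation. The gradient flow in Section 4 is Bour's \cite{Bo}. Excluding a bubble by bounding the order of its group at infinity, and then applying an embedding obstruction, is also a step in \cite{La}.

In Section 1 we choose a conformal metric with prescribed $Q$-curvature. Section 2 contains the curvature identities, and in Section 3 we combine them to prove Theorem \ref{C}. In Section 4 we produce Bach-flat limits and analyze bubbling. Theorems \ref{A} and \ref{D} are proved in Section 5, and Theorem \ref{B} in Section 6.

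\section{An existence result}

Throughout the paper $\Delta=-\nabla^*\nabla$. We set
\[
S=\frac{R}{12},\qquad \rho=\frac{|E|}{\sqrt{12}},\qquad w=\|W^+\|.
\]
The $Q$-curvature is
\begin{equation}\label{Q}
Q=\tfrac12\sigma_2(A)-\tfrac1{12}\Delta R=-\Delta S+3S^2-3\rho^2 .
\end{equation}
If $g=e^{2u}g_1$, then $2Q_ge^{4u}=\mathcal P_1u+2Q_1$, where $\mathcal P_1$ is the Paneitz operator of $g_1$. We use the following known results.

\begin{theorem}\label{known}
Let $(M^4,g)$ be closed, with $Y(M^4,g)>0$ and $\int\sigma_2(A)>0$.
\begin{enumerate}
\item[(i)] \cite{CGY1} The class $[g]$ contains a metric with $Ric>0$. In particular, $\pi_1(M^4)$ is finite.
\item[(ii)] \cite[\S4]{CGY1} For every $\delta\in(0,1]$, the class $[g]$ contains a metric with $R>0$ and $\sigma_2(A)-\frac\delta4\Delta R>0$.
\item[(iii)] \cite{Gu2} The kernel of the Paneitz operator consists of the constants.
\end{enumerate}
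\end{theorem}

Part (ii) is also equation $(\star\star)_\delta$ of \cite[\S1]{CGY2} with $\alpha=0$.

\begin{proposition}\label{gauge}
Let $(M^4,g)$ be closed and oriented, with $Y(M^4,g)>0$ and $0<\int w^2\le\int\sigma_2(A)$. Then $[g]$ contains a smooth metric with $S>0$ and $Q\ge\frac12w^2$.
\end{proposition}

\begin{proof}
Taking $\delta=\frac23$ in Theorem \ref{known}(ii), we get $g_1\in[g]$ with $S_1>0$ and $Q_1>0$. Since $\int2Q_1=\int\sigma_2(A)$, there is a constant $c\ge0$ such that $w_1^2+c-2Q_1$ has mean zero. By Theorem \ref{known}(iii) we can solve
\[
\mathcal P_1u+2Q_1=w_1^2+c .
\]
The metric $e^{2u}g_1$ then has $2Q=w^2+ce^{-4u}$.

The metrics $e^{2tu}g_1$, $0\le t\le1$, satisfy $2Qe^{4tu}=2(1-t)Q_1+t(w_1^2+c)\ge0$. By \eqref{Q}, each of them has $-\Delta S+3S^2\ge0$. If $\min S$ reached zero at some first value of $t$, the strong maximum principle would give $S\equiv0$, contradicting $Y>0$. So $S>0$ at $t=1$.
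\end{proof}

\section{Weitzenb\"ock formulas for Bach-flat metrics}

In this section and the next, $M^4$ is closed and oriented, and repeated indices are summed. We identify vectors with $1$-forms, and a $2$-form $\eta$ with the skew endomorphism $v\mapsto\iota_v\eta$. Forms are normed by $|e^1\wedge e^2|=1$, and $\dv=-\delta$.

Let $\omega_1,\omega_2,\omega_3$ be a local orthogonal frame of $\Lambda^+$ with $|\omega_a|^2=2$, whose endomorphisms satisfy $J_1J_2=J_3$. Indices $a,b,c$ refer to this frame, and all derivatives, including $d$ and $\delta$, are coupled to the connection on $\Lambda^+$.

We write $W=(W_{ab})$ for the symmetric trace-free matrix of $W^+$, with the Hilbert--Schmidt norm $w$. (The tensor $W^-$ does not appear in these two sections.) The curvature operator sends $\omega_a$ to
\[
F_a=(W_{ab}+S\delta_{ab})\omega_b+B_a,\qquad B_a=\tfrac12(J_aE+EJ_a)\in\Lambda^- .
\]
For a $\Lambda^+$-valued form $s$ we have $(d^2s)_a=-\varepsilon_{abc}F_b\wedge s_c$, and the Bianchi identity is $dF_a=0$. Put
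\[
\mu=w/\sqrt6,\qquad P=\tfrac12A=\tfrac12(E+Sg).
\]
We will use the elementary facts
\begin{equation}\label{elem}
\lambda_{\max}(W)\le2\mu,\qquad \tr W^3\le\mu w^2,\qquad
\sum_a|B_a|^2=6\rho^2,\qquad \sum_a|B_av|^2=3\rho^2|v|^2 .
\end{equation}

Let $\cC$ be the bundle of triples of vectors $Z=(Z_a)$ with $J_aZ_a=0$. If $\Gamma=(\Gamma_{ab})$ is a symmetric trace-free matrix of vectors, define $\cD\Gamma\in\cC$ by $(\cD\Gamma)_a=J_b\Gamma_{ab}$. We set
\[
C=\cD(\nabla W),\qquad v\cdot W=\cD(v\otimes W).
\]
Thus $C_a=\dv(W_{ab}\omega_b)$ represents the divergence of $W^+$, and $|v\cdot W|=w|v|$. Where $w\ne0$, we write $Z=Z^\parallel+Z^\perp$, with $Z^\parallel$ the orthogonal projection of $Z\in\cC$ onto the subspace $\{v\cdot W\}$.

\begin{lemma}\label{alg}
\begin{enumerate}
\item[(i)] For $Z\in\cC$ we have $W(Z,Z):=W_{ab}\la Z_a,Z_b\ra\le\mu|Z|^2$.
\item[(ii)] If $w\neq0$ and $W_{ab}\Gamma_{ab}=0$, then
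$|\Gamma|^2\ge\frac23|(\cD\Gamma)^\parallel|^2+\frac25|(\cD\Gamma)^\perp|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Diagonalize $W$. The vectors $J_1Z_1,J_2Z_2,J_3Z_3$ sum to zero, so their lengths are the sides of a triangle. Heron's formula gives $\sum|Z_a|^4\le\frac12|Z|^4$, that is, $\sum(|Z_a|^2-\frac13|Z|^2)^2\le\frac16|Z|^4$. Now use $\tr W=0$ and the Cauchy--Schwarz inequality.

(ii) We have $(\cD^*Z)_{ab}=-\frac12(J_aZ_b+J_bZ_a)$, and hence $\cD\cD^*Z=\frac52Z$. The projection of $\cD^*Z$ onto $\{v\otimes W\}$ has norm $|Z^\parallel|$, and $\Gamma$ is orthogonal to this subspace. Therefore
\[
2\la\cD\Gamma,Z\ra\le|\Gamma|^2+\tfrac32|Z^\parallel|^2+\tfrac52|Z^\perp|^2 .
\]
Take $Z=\frac23(\cD\Gamma)^\parallel+\frac25(\cD\Gamma)^\perp$.
\end{proof}

Define a $\cC$-valued $1$-form $T$ by $T(v)=(Pv)\cdot W$. We write $d^-$ for the anti-self-dual part of $d$.

\begin{lemma}\label{first}
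Every metric satisfies $\delta C=0$ and $\dv B_a=C_a+J_a\nabla S$. If $g$ is Bach-flat, then also
\begin{equation}\label{bach}
d^-C_a=-W_{ab}B_b .
\end{equation}
\end{lemma}

\begin{proof}
Up to sign, $\delta C_a$ is the Hodge dual of $\varepsilon_{abc}F_b\wedge W_{ce}\omega_e$. This vanishes because the matrix $(W+S\,Id)W$ is symmetric. Since $\delta=-*d\,*$, the identity $dF_a=0$ says that the self-dual and anti-self-dual parts of $F_a$ have the same divergence. This gives the formula for $\dv B_a$.

The Bach tensor can be expressed in terms of $W^+$ alone \cite{De}:
\[
\mathcal B_{jl}=(2\nabla^i\nabla^k+R^{ik})W^+_{ijkl},\qquad
W^+_{ijkl}=\tfrac12W_{ab}(\omega_a)_{ij}(\omega_b)_{kl}.
\]
With $\Theta^a_{il}=\la\nabla_iC_a+T(e_i)_a,e_l\ra$, this reads $\mathcal B_{jl}=(\omega_a)_{ij}\Theta^a_{il}$. Because $\nabla C+T$ takes values in $\cC$, we have $(\omega_a)_{ij}\Theta^a_{li}=0$. Hence $\mathcal B_{jl}=(\omega_a)_{ij}\eta^a_{il}$, where $\eta^a_{il}=\Theta^a_{il}-\Theta^a_{li}$. From
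\begin{equation}\label{JP}
J_bP+PJ_b=B_b+SJ_b
\end{equation}
we get $\eta^a=dC_a+W_{ab}(B_b+S\omega_b)$. The contraction above maps $\Lambda^+\otimes\Lambda^-$ isomorphically onto the trace-free symmetric tensors, and maps $\Lambda^+\otimes\Lambda^+$ into $\mathbb Rg\oplus\Lambda^+$. So $\mathcal B=0$ forces $(\eta^a)^-=0$.
\end{proof}

The next formula is the key identity. The terms coupling $\nabla W$ with $E$ cancel, and so do the terms $E(C_a,C_a)$.

\begin{proposition}\label{key}
If $g$ is Bach-flat, then
\begin{equation}\label{keyeq}
\la\Delta C+2\dv T,C\ra=6S|C|^2-6W(C,C)+2\la C,\nabla S\cdot W\ra .
\end{equation}
\end{proposition}

\begin{proof}
Let $K_b=\frac12\varepsilon_{bac}\,C_a\wedge C_c$. Since $\delta C=0$, the Weitzenb\"ock formula for $\Lambda^+$-valued $1$-forms gives
\[
\la\delta dC,C\ra=-\la\Delta C,C\ra+Ric(C_a,C_a)-2\la F_b,K_b\ra .
\]
On the other hand, $dC=2d^-C+*dC$, and
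\[
\la\delta*dC,C\ra\,dvol=C_a\wedge(d^2C)_a=2F_b\wedge K_b=2\la F_b^+-F_b^-,K_b\ra\,dvol .
\]
Combining these,
\begin{equation}\label{k1}
\la\Delta C,C\ra=-2\la\delta d^-C,C\ra+Ric(C_a,C_a)-4\la F_b^+,K_b\ra .
\end{equation}

Diagonalize $W$ at the point in question. Using $J_aC_a=0$, we find
\[
\la\omega_1,K_1\ra=\la J_1C_2,C_3\ra=\la J_2C_2,J_3C_3\ra=|C_1|^2-\tfrac12|C|^2,
\]
and similarly for the other two indices. Therefore
\begin{equation}\label{k2}
\la F_b^+,K_b\ra=W(C,C)-\tfrac12S|C|^2 .
\end{equation}
By Lemma \ref{first},
\begin{equation}\label{k3}
\delta d^-C_a=\dv(W_{ab}B_b)=B_b\nabla W_{ab}+W_{ab}C_b+(\nabla S\cdot W)_a .
\end{equation}
Finally, $\dv P=2\nabla S$ and \eqref{JP} give
\begin{equation}\label{k4}
(\dv T)_a=2(\nabla S\cdot W)_a+J_bP\nabla W_{ab}
=2(\nabla S\cdot W)_a+B_b\nabla W_{ab}+SC_a-PC_a .
\end{equation}
Substitute \eqref{k2} and \eqref{k3} into \eqref{k1}, and add twice the inner product of \eqref{k4} with $C$. Since $Ric=2P+2Sg$, the result is \eqref{keyeq}.
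\end{proof}

Assume now that $S>0$, and put
\[
y=S-\mu,\qquad \xi=\frac{\nabla S}{S},\qquad \zeta=-\frac{\Delta S}{S},\qquad D=\nabla w-w\xi ,
\]
\[
\widetilde T(v)=\bigl(Pv-\tfrac12\mu v\bigr)\cdot W,\qquad
U=\nabla C-\xi\otimes C+\widetilde T .
\]
The functions $w$ and $\mu$ are Lipschitz, which suffices for the integrations by parts below. Note that $P-\frac12\mu g=\frac12(E+yg)$, so
\begin{equation}\label{Tnorm}
|\widetilde T|^2=(3\rho^2+y^2)w^2 .
\end{equation}

\begin{proposition}\label{three}
If $g$ is Bach-flat and $S>0$, then
\begin{align}
0&\ge\int\Bigl\{|\nabla W-\xi\otimes W|^2-|C|^2+(6y+\zeta)w^2\Bigr\},\label{I}\\
0&\ge\int\frac1S\Bigl\{|U|^2-(3\rho^2+y^2)w^2+\bigl(\tfrac12\zeta+6S-7\mu\bigr)|C|^2\notag\\
&\hspace{5cm}+\la C,(2\nabla S-\nabla\mu)\cdot W\ra\Bigr\},\label{II}\\
0&\ge\int\frac1S\Bigl\{\mu|C|^2-2\rho^2w^2-\tfrac1{\sqrt2}\rho|C||D|\Bigr\}.\label{III}
\end{align}
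\end{proposition}

\begin{proof}
On every closed oriented four-manifold one has Derdzi\'nski's formula (\cite{De}; see \cite[(3.23)]{CGY2}), which in our normalization is
\begin{equation}\label{der}
\int\bigl\{|\nabla W|^2-|C|^2+6Sw^2-6\tr W^3\bigr\}=0 .
\end{equation}
Since $\dv\xi=-\zeta-|\xi|^2$, we also have
\[
\int\bigl\{-2\la\nabla W,\xi\otimes W\ra+(|\xi|^2+\zeta)w^2\bigr\}=0.
\]
Adding these and using \eqref{elem} gives \eqref{I}.

Next, $2\dv\widetilde T=2\dv T-\mu C-\nabla\mu\cdot W$. By Proposition \ref{key} and Lemma \ref{alg}(i),
\[
\la\Delta C+2\dv\widetilde T,C\ra\ge(6S-7\mu)|C|^2+\la C,(2\nabla S-\nabla\mu)\cdot W\ra .
\]
Divide by $S$ and integrate. With $V=\xi\otimes C$, the left side becomes $-\int S^{-1}\la\nabla C+2\widetilde T,\nabla C-V\ra$. Now
\[
\la\nabla C+2\widetilde T,\nabla C-V\ra=|U|^2-|\widetilde T|^2+\la\nabla C,V\ra-|V|^2,
\]
and
\[
\int S^{-1}\la\nabla C,V\ra=\frac12\int\bigl\la\nabla|C|^2,S^{-2}\nabla S\bigr\ra
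=\int S^{-1}\bigl(\tfrac12\zeta|C|^2+|V|^2\bigr).
\]
Together with \eqref{Tnorm}, this proves \eqref{II}.

Finally, pair \eqref{bach} with $fB_a$, where $f=\mu/S$. By Lemma \ref{first} and $J_aC_a=0$,
\[
\int fW_{ab}\la B_a,B_b\ra=\int\la C_a,\dv(fB_a)\ra=\int\bigl\{f|C|^2+\la C_a,B_a\nabla f\ra\bigr\}.
\]
By \eqref{elem}, the integrand on the left is at most $12f\mu\rho^2=2\rho^2w^2/S$. Since $\nabla f=D/(\sqrt6S)$, the last term on the right has absolute value at most $\rho|C||D|/(\sqrt2S)$. This is \eqref{III}.
\end{proof}

\section{The proof of Theorem C}

Suppose that $W^+\not\equiv0$ and $\int w^2\le\int\sigma_2(A)$. We must show that equality holds and identify the metric. Bach-flatness is conformally invariant, so by Proposition \ref{gauge} we may assume
\[
S>0,\qquad \lambda:=Q-3\mu^2\ge0 .
\]
From \eqref{Q} and $\mu^2-S^2=y^2-2Sy$ we get
\begin{equation}\label{zeta}
\zeta=\frac{3\rho^2+3y^2+\lambda}{S}-6y .
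\end{equation}

Add \eqref{II}, five times \eqref{I} and six times \eqref{III}, and substitute \eqref{zeta}. The terms in $\rho^2w^2$ cancel, since $-3+15-12=0$. With $t=y/S$, we obtain
\begin{equation}\label{total}
0\ge\int\Bigl\{\frac{|U|^2}{S}+\frac{(14y^2+5\lambda)w^2}{S}+\frac{\lambda|C|^2}{2S^2}+G\Bigr\},
\end{equation}
where
\[
\begin{split}
G={}&\Bigl(\frac{3\rho^2}{2S^2}+\frac32t^2-2t\Bigr)|C|^2+\frac1S\la C,(2\nabla S-\nabla\mu)\cdot W\ra\\
&-3\sqrt2\,\frac\rho S|C||D|+5|\nabla W-\xi\otimes W|^2 .
\end{split}
\]

\begin{lemma}
$G\ge\frac16|C|^2$ almost everywhere.
\end{lemma}

\begin{proof}
At almost every point of $\{w=0\}$ we have $\nabla W=0$, and both sides vanish. Where $w>0$, put
\[
p=\frac{\nabla w}{w}\cdot W,\qquad q=\frac Dw\cdot W,\qquad \Gamma=\nabla W-\frac{\nabla w}{w}\otimes W .
\]
Then $p=p^\parallel$, $q=q^\parallel$, $|q|=|D|$, $W_{ab}\Gamma_{ab}=0$ and $\cD\Gamma=C-p$. Since $\xi\cdot W=p-q$ and $\nabla\mu\cdot W=\mu p$, we have
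\[
S^{-1}(2\nabla S-\nabla\mu)\cdot W=(1+t)p-2q .
\]
By Lemma \ref{alg}(ii),
\[
5|\nabla W-\xi\otimes W|^2=5|D|^2+5|\Gamma|^2\ge5|D|^2+\tfrac{10}3|C^\parallel-p|^2+2|C^\perp|^2 .
\]
Completing three squares,
\begin{align*}
\frac{3\rho^2}{2S^2}|C|^2-3\sqrt2\,\frac\rho S|C||D|+3|D|^2&\ge0,\\
2|D|^2-2\la C,q\ra&\ge-\tfrac12|C^\parallel|^2,\\
\tfrac{10}3|C^\parallel-p|^2+(1+t)\la C,p\ra&\ge\bigl(1+t-\tfrac3{40}(1+t)^2\bigr)|C^\parallel|^2 .
\end{align*}
It follows that
\[
G\ge\frac{57t^2-46t+17}{40}\,|C^\parallel|^2+\frac{3t^2-4t+4}{2}\,|C^\perp|^2 .
\]
The minima of the two coefficients over $t\in\mathbb R$ are $\frac{11}{57}$ and $\frac43$, and both exceed $\frac16$.
\end{proof}

Every term in \eqref{total} is therefore non-negative and must vanish. Thus $C\equiv0$ and $U\equiv0$, whence $\widetilde T\equiv0$. On the non-empty open set $O=\{w>0\}$ we have $y=\lambda=0$, and $E=0$ by \eqref{Tnorm}. So $S$ is locally constant on $O$, and hence so is $w=\sqrt6S$. Each component of $O$ is then closed, which means that $O=M^4$.

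Consequently the metric is Einstein and $w^2=6S^2=\sigma_2(A)$, so equality holds in \eqref{gap2}. Moreover, \eqref{der} and \eqref{elem} give $\nabla W=0$ and $\tr W^3=\mu w^2$. The eigenvalues of $W$ are thus $2S,-S,-S$, and the simple eigenspace is a parallel line in $\Lambda^+$. On at most a double cover it is spanned by a K\"ahler form.

Conversely, a K\"ahler--Einstein metric has $w^2=\frac1{24}R^2=\sigma_2(A)$. \qed

\section{Decreasing the Weyl functional}

From now on $W$ again denotes the full Weyl tensor. Evaluating $\int\sigma_2(A)$ on a Yamabe minimizer, and using Aubin's bound, we have
\begin{equation}\label{Ys}
24\int\sigma_2(A)\le Y^2,\qquad Y\le Y(S^4)=\sqrt{384}\,\pi .
\end{equation}
In particular, $\int\sigma_2(A)\le16\pi^2$ when $Y>0$.

For $0<\alpha<1$ consider the functional
\[
\mathcal F^\alpha=(1-\alpha)\cW+\frac\alpha2\int|E|^2=\cW+\frac{\alpha}{24}\int R^2-8\pi^2\alpha\chi .
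\]

\begin{theorem}[Bour {\cite[\S1.2]{Bo}}]\label{bour}
Let $(M^4,g_0)$ be closed, with $Y>0$ and $\mathcal F^\alpha(g_0)\le(1-\alpha)8\pi^2\chi(M^4)$. Let $g_t$ be the maximal solution of $\partial_tg=-2\nabla\mathcal F^\alpha$ starting at $g_0$. Then, along some sequence of times, one of the following occurs:
\begin{enumerate}
\item[(1)] $g_t$ converges smoothly, modulo diffeomorphisms, to a critical metric of $\mathcal F^\alpha$ on $M^4$;
\item[(2)] rescalings of $g_t$ converge in the pointed smooth topology to a complete, non-compact, non-flat manifold which is Bach-flat and scalar-flat.
\end{enumerate}
\end{theorem}

For the rest of this section, $M^4$ is a closed manifold admitting a metric with $Y>0$ and $\int\sigma_2(A)>0$. Put
\[
m=\inf\{\cW(g):Y(M^4,g)>0\},\qquad \sigma=8\pi^2\chi(M^4)-m\in(0,16\pi^2].
\]

\begin{proposition}\label{limit}
Given $\epsilon\in(0,\sigma)$, there are metrics $h_j$ on $M^4$ with
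\begin{equation}\label{bounds}
Y(M^4,h_j)>0,\qquad \cW(h_j)\le m+\epsilon,\qquad \frac12\int|E_{h_j}|^2\le16\pi^2-\sigma+\epsilon,
\end{equation}
which converge in the pointed smooth topology to a complete Bach-flat manifold $(X,h)$. Moreover, either
\begin{enumerate}
\item[(a)] $X=M^4$ and $Y(M^4,h)>0$, or
\item[(b)] $X$ is non-compact, and $h$ is scalar-flat but not flat.
\end{enumerate}
\end{proposition}

\begin{proof}
For small $\alpha$, choose a Yamabe minimizer $g_0$ with $Y>0$ and $\cW(g_0)\le m+\alpha^2$. Then
\[
\frac12\int|E|^2=\frac{Y^2}{24}-\int\sigma_2(A)\le16\pi^2-\sigma+\alpha^2 .
\]
Hence, along the flow,
\begin{equation}\label{Fb}
\mathcal F^\alpha(g_t)\le\mathcal F^\alpha(g_0)\le(1-\alpha)m+\alpha(16\pi^2-\sigma)+\alpha^2 .
\end{equation}
If $\alpha$ is small, Theorem \ref{bour} applies and \eqref{Fb} gives $\cW(g_t)\le m+\epsilon$. By \eqref{Ys} and the continuity of the Yamabe invariant,
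\[
Y(M^4,g_t)\ge Y_0:=\sqrt{24(\sigma-\epsilon)} .
\]
In particular $\cW(g_t)\ge m$. Inserting this into \eqref{Fb} gives $\frac12\int|E|^2\le16\pi^2-\sigma+\alpha$. Thus every $g_t$ satisfies the scale-invariant conditions \eqref{bounds}. If case (2) of Theorem \ref{bour} occurs for some small $\alpha$, we obtain (b).

Otherwise, for each small $\alpha$ we have a unit-volume critical metric $g^\alpha$ satisfying \eqref{bounds} and $Y\ge Y_0$. The trace of the Euler--Lagrange equation is $\Delta R=0$. So $R$ is constant, and the equation becomes $\mathcal B=c\alpha RE$ with $c$ a universal constant. Since $R^2=24\int\sigma_2(A)+12\int|E|^2$, the scalar curvature is bounded independently of $\alpha$. The equation has the form $\Delta Ric=Rm*Ric$, with coefficients bounded independently of $\alpha$.

Let $K_\alpha=\max|Rm|$. Rescale to $K_\alpha g^\alpha$, and take a base point where the maximum is attained. The bound $Y\ge Y_0$ gives a uniform Sobolev inequality on small balls. This yields a lower bound for their volume, and hence for the injectivity radius \cite{CGT}. Elliptic estimates (see \cite[Theorem 3.1]{TV1}) bound all derivatives of the curvature. As $\alpha\to0$, a subsequence therefore converges to a complete Bach-flat limit. We are in case (a) if $K_\alpha$ stays bounded along the subsequence, and in case (b) if $K_\alpha\to\infty$.
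\end{proof}

To analyze case (b) we use the following structure theorem. It combines results of Tian and Viaclovsky (\cite[\S3]{TV1}, \cite[Theorem 1.1]{TV2}) with the decay estimates of Streets \cite{St} and Ache and Viaclovsky \cite{AV}.

\begin{theorem}\label{ale}
Let $(X^4,h)$ be complete, non-compact, Bach-flat and scalar-flat, with $\int|Rm|^2<\infty$. Suppose that $\|f\|_{L^4}\le C_S\|\nabla f\|_{L^2}$ for all compactly supported $f$. Then $X$ has finitely many ends. Each has coordinates $x\in(\mathbb R^4\setminus\text{ball})/\Gamma$, where $\Gamma\subset SO(4)$ is finite and acts freely on $S^3$, in which $\partial^k(h_{ij}-\delta_{ij})=O(|x|^{-2-k})$ for all $k\ge0$.
\end{theorem}

Let $\widetilde M$ be $M^4$ itself if $M^4$ is orientable, and the orientation double cover otherwise. Let $d\in\{1,2\}$ be the degree of $\widetilde M\to M^4$.

\begin{proposition}\label{bubble}
Suppose that $\widetilde M$ is simply connected, $b_2(\widetilde M)\le1$ and $d(\sigma-\epsilon)>4\pi^2$. In case (b) of Proposition \ref{limit}, the following hold.
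\begin{enumerate}
\item[(i)] $(X,h)$ is conformal to the complement of a point in a smooth, closed, Bach-flat manifold $\widehat X$ with $Y>0$.
\item[(ii)] $\widehat X$ is not conformal to the round sphere.
\item[(iii)] $M^4$ is diffeomorphic to $\widehat X\# M'$, where $M'$ carries a metric $h'$ with $Y(M',h')>0$ and $\cW(h')\le m+2\epsilon-\cW(\widehat X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Passing to the limit in \eqref{bounds} and in $Y(M^4,h_j)\ge Y_0$, we get $\int_X|Rm|^2<\infty$ and
\begin{equation}\label{sob}
Y_0\|f\|_{L^4}^2\le6\int_X|\nabla f|^2\qquad\text{for all } f\in C_c^\infty(X).
\end{equation}
So Theorem \ref{ale} applies.

\smallskip\noindent\emph{Step 1: each group $\Gamma$ is trivial.}
An annulus in an end of $X$ is orientable, so for large $j$ its copy in $M^4$ lifts to $\widetilde M$. The lifted metrics have positive Yamabe invariant, and by \eqref{Ys},
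\[
Y(\widetilde M,h_j)^2\ge24d(\sigma-\epsilon)>96\pi^2 .
\]
Testing with radial functions supported in distant annuli gives $\limsup Y(\widetilde M,h_j)^2\le384\pi^2/|\Gamma|$. Hence $|\Gamma|\le3$.

The hypersurface $S^3/\Gamma$ separates the simply connected manifold $\widetilde M$. By the Mayer--Vietoris sequence with rational coefficients, both sides have $b_1=0$, and their second Betti numbers add up to $b_2(\widetilde M)\le1$. So one side is a rational homology ball. By Poincar\'e--Lefschetz duality, the first homology group of the boundary of such a ball has square order. This excludes $|\Gamma|=2$ and $|\Gamma|=3$.

\smallskip\noindent\emph{Step 2: compactification.}
On each end, the metric $|x|^{-4}h$ extends over $z=0$ as a $C^{1,1}$ metric in the coordinates $z=x/|x|^2$. On a small ball about $0$, solve $6\Delta u=Ru$ with $u>0$. Multiplying the metric by $u^2$, we obtain a scalar-flat metric $\hat h$ which is Bach-flat away from $0$ and lies in $W^{2,p}$ for every $p<\infty$.

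Pass to harmonic coordinates; the change of coordinates is of class $C^2$. Away from $0$, the equation $\Delta Ric=Rm*Ric$ takes the form
\[
\partial_k\partial_l(\hat h^{kl}Ric_{ij})=\partial_kf^k_{ij}+f_{ij},\qquad f^k_{ij},\,f_{ij}\in L^p .
\]
Because $Ric\in L^p$ with $p>2$, a cut-off argument shows that this holds across $0$ in the sense of distributions. Elliptic regularity gives $Ric\in W^{1,p}$. The equation $\hat h^{kl}\partial_k\partial_l\hat h_{ij}=-2Ric_{ij}+\partial\hat h*\partial\hat h$ then gives $\hat h\in W^{3,p}$. Iterating, we find that $\hat h$ is smooth.

Adding one point to each end thus produces a smooth, closed, Bach-flat conformal manifold $\widehat X$. Points have zero capacity, so \eqref{sob} implies $Y(\widehat X)\ge Y_0$.

\smallskip\noindent\emph{Step 3: there is only one end.}
Let $k$ be the number of ends. The Chern--Gauss--Bonnet formula on $X$ reads
\[
8\pi^2(\chi(X)-k)=\int_X\bigl(\|W\|^2-\tfrac12|E|^2\bigr).
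\]
Since $\chi(\widehat X)=\chi(X)+k$, comparison with \eqref{gb} gives
\[
\int_{\widehat X}\sigma_2(A)=16\pi^2k-\frac12\int_X|E|^2 .
\]
The left side is at most $16\pi^2$, and $\frac12\int_X|E|^2<16\pi^2$ by \eqref{bounds}. Hence $k=1$, which proves (i). If $\widehat X$ were conformal to the round sphere, the same formula would give $E=0$, and $h$ would be flat. This proves (ii).

\smallskip\noindent\emph{Step 4: removing the bubble.}
Let $X_r\subset X$ be the compact region bounded by $\{|x|=r\}$. Take $r$ large, and then $j$ so large that $X_{r^2}$ embeds in $M^4$ with $h_j$ as close to $h$ in $C^2$ as we wish. Form $M'$ by replacing $X_r\subset M^4$ with the Euclidean ball $\{|x|\le r\}$. Then $M^4\cong\widehat X\#M'$.

Let $h'$ be Euclidean on the ball and equal to $h_j$ outside $\{|x|\le2r\}$, interpolating with a cut-off function in between. Below, $o(1)$ denotes quantities tending to zero as $r\to\infty$. On $\{|x|\le r^2\}\subset M'$ we have $h'_{ij}=\delta_{ij}+o(1)$ and $\int|Rm|^2=o(1)$. In particular,
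\[
\cW(h')\le\cW(h_j)-\cW(\widehat X)+o(1).
\]

It remains to show that $Y(M',h')>0$. Let $\theta$ equal $0$ on $\{|x|\le2r\}$, equal $\pi/2$ outside $\{|x|\le r^2\}$, and be linear in $\log|x|$ in between. Then $\|\nabla\theta\|_{L^4}=o(1)$. The quadratic form $\mathcal E(f)=\int(6|\nabla f|^2+Rf^2)$ of $h'$ satisfies
\[
\mathcal E(f)=\mathcal E(f\cos\theta)+\mathcal E(f\sin\theta)-6\int|\nabla\theta|^2f^2 .
\]
The Euclidean Sobolev inequality gives $\mathcal E(f\cos\theta)\ge(Y(S^4)-o(1))\|f\cos\theta\|_{L^4}^2$. Since $h'=h_j$ on the support of $\sin\theta$, we also have $\mathcal E(f\sin\theta)\ge Y_0\|f\sin\theta\|_{L^4}^2$. Finally,
\[
\|f\|_{L^4}^2\le\|f\cos\theta\|_{L^4}^2+\|f\sin\theta\|_{L^4}^2 .
\]
By H\"older's inequality, we conclude that $\mathcal E(f)\ge(Y_0-o(1))\|f\|_{L^4}^2$.
\end{proof}

\section{The proofs of Theorems A and D}

\begin{lemma}\label{top}
Let $(N^4,g)$ be closed and oriented, with $Y>0$ and $\int\|W^+\|^2<\int\sigma_2(A)$.
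\begin{enumerate}
\item[(i)] $N$ is simply connected and $b_2^+(N)=0$.
\item[(ii)] If, in addition, $g$ is Bach-flat and $b_2(N)\le1$, then $(N,g)$ is conformal to the round $S^4$ or to $\overline{\CP}{}^2$ with the Fubini--Study metric.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Theorem \ref{known}(i), $\pi_1(N)$ is finite, and the universal cover satisfies the same hypotheses. Gursky's inequality \cite{Gu1} states that \eqref{gap2} holds whenever $Y>0$ and $b_2^+>0$. So $b_2^+=0$ for both manifolds, and both have $\chi+\tau=2(1-b_1+b_2^+)=2$. The covering therefore has degree one.

(ii) By Theorem \ref{C}, $W^+\equiv0$. If $b_2=0$, then $W\equiv0$ by \eqref{gb}, and Kuiper's theorem \cite{Ku} applies. If $b_2=1$, then \eqref{gb} gives $\int\|W^-\|^2=12\pi^2=\int\sigma_2(A)$. This is the case of equality in Theorem \ref{C} for the opposite orientation, so $g$ is conformal to an Einstein metric. Hitchin's classification \cite{Hi} of half conformally flat Einstein metrics with $R>0$ completes the proof.
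\end{proof}

Both theorems follow from the next statement, in which $\widetilde M$ and $d$ are as in Section 4.

\begin{proposition}\label{class}
Let $(M^4,g)$ be closed with $Y>0$. Suppose that $n=b_2(\widetilde M)\le1$, and that $\int\|W^+\|^2<\int\sigma_2(A)$ for some orientation of $\widetilde M$. Then $M^4$ is diffeomorphic to $S^4$, $\RP^4$ or $\CP^2$.
\end{proposition}

\begin{proof}
By Lemma \ref{top}, $\widetilde M$ is simply connected, with $\chi=2+n$ and $\tau=-n$. If $d=2$, then $\tau=0$ and so $n=0$. By \eqref{gb}, for any metric on $M^4$ the following conditions are equivalent:
\begin{equation}\label{equiv}
\int_{\widetilde M}\|W^+\|^2<\int_{\widetilde M}\sigma_2(A),\qquad
\int_{\widetilde M}\|W^+\|^2<\frac{4\pi^2}3(4-n),\qquad d\,\cW<L_n .
\end{equation}
Here $L_0=\frac{32}3\pi^2$ and $L_1=20\pi^2$. Choose $\epsilon>0$ with $d(m+2\epsilon)<L_n$. Then
\[
d(\sigma-\epsilon)>8\pi^2(2+n)-L_n\ge4\pi^2,
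\]
so Propositions \ref{limit} and \ref{bubble} apply.

In case (a), the Bach-flat metric $h$ satisfies \eqref{equiv}. By Lemma \ref{top}(ii), $\widetilde M$ is conformal to $S^4$ or $\overline{\CP}{}^2$. If $d=2$, the deck transformation is a fixed-point-free conformal involution of $S^4$. It is conjugate to an isometry, hence to the antipodal map, and so $M^4\cong\RP^4$.

In case (b) we have $M^4\cong\widehat X\#M'$. The universal cover $N$ of $\widehat X$ has degree at most $d$ and is a connected summand of $\widetilde M$. Thus $b_2^+(N)=0$ and $b_2(N)\le n$. We claim that
\[
\int_N\|W^+\|^2<\frac{4\pi^2}{3}(4-n)\le\frac{4\pi^2}{3}\bigl(4-b_2(N)\bigr).
\]
If $d=1$, orient $X$ by its embeddings into $M^4$, passing to a subsequence. The claim then follows from lower semicontinuity and $\cW(h_j)\le m+\epsilon<L_n$. If $d=2$, then $\tau(N)=0$, and the left side is at most $\cW(\widehat X)\le m+\epsilon<\frac{16}3\pi^2$.

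By the claim, Lemma \ref{top}(ii) applies to $N$. Since $\widehat X$ is not the round sphere, only two possibilities remain:
\[
n=1\ \text{ and }\ \widehat X=\overline{\CP}{}^2,\qquad\text{or}\qquad d=2\ \text{ and }\ \widehat X=\RP^4 .
\]
In both cases $M'$ is simply connected and $\chi(M')=2$. By Proposition \ref{bubble}(iii), we have $\cW(h')<20\pi^2-12\pi^2=8\pi^2$ in the first case, and $\cW(h')<\frac{16}3\pi^2$ in the second. Thus $h'$ satisfies \eqref{cgy}. By \cite[Theorem A]{CGY2}, $M'$ is diffeomorphic to $S^4$, and therefore $M^4\cong\widehat X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Inequality \eqref{main} passes to $\widetilde M$. Orient $\widetilde M$ so that $\tau\le0$. Then, on $\widetilde M$,
\[
\int\|W^+\|^2\le\frac12\int\|W\|^2<\int\sigma_2(A).
\]
By Lemma \ref{top}(i), $\chi=2+n$ and $\tau=-n$, where $n=b_2(\widetilde M)$. The signature formula and \eqref{main} give $12\pi^2n<\frac{16}3\pi^2(2+n)$, so $n\le1$. Now apply Proposition \ref{class}.
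\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Here $\widetilde M=M^4$, and the failure of \eqref{gap} is the failure of \eqref{gap2}. Proposition \ref{class} gives the diffeomorphism type, and Lemma \ref{top}(i) fixes the orientation.
\end{proof}

\section{The proof of Theorem B}

If $\chi(M^4)=0$, then equality also holds in \eqref{cgy}, and conclusion (2) follows from \cite[Theorem B]{CGY2}. So assume that $\chi(M^4)>0$. Then $\cW(g)=2\int\sigma_2(A)>0$.

If $g$ were not Bach-flat, a small perturbation would decrease $\cW$ and keep $Y>0$, contradicting Theorem \ref{A}. Thus $g$ is Bach-flat. Its universal cover $N$ is closed by Theorem \ref{known}(i), and on $N$ we have
\begin{equation}\label{last}
\int\|W^+\|^2+\int\|W^-\|^2=2\int\sigma_2(A).
\end{equation}

Suppose that $W^+\equiv0$ for one of the orientations of $N$. Then $b_2^+(N)=0$ by Lemma \ref{top}(i). With $n=b_2(N)$, equations \eqref{gb} and \eqref{last} give $12\pi^2n=8\pi^2(4-n)$. This says $5n=8$, which is impossible.

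Hence neither $W^+$ nor $W^-$ vanishes identically. By \eqref{last}, equality holds in Theorem \ref{C} for both orientations. As shown in Section 3, the conformal class on $N$ then contains Einstein metrics $g_+$ and $g_-$ of positive scalar curvature, such that $W^\pm$ is parallel for $g_\pm$.

Since $W\not\equiv0$, Obata's theorem \cite{Ob} shows that the class contains only one Einstein metric of unit volume. Thus $g_+=g_-$ after scaling, and the deck transformations are isometries of this metric. It is locally symmetric and Einstein, with $R>0$ and $W^\pm\ne0$. By the classification of four-dimensional symmetric spaces, $N$ is the product of two round $2$-spheres of equal radii. This is conclusion (1). \qed

\begin{thebibliography}{CGY2}

\bibitem[AV]{AV} A. Ache and J. Viaclovsky, \emph{Obstruction-flat asymptotically locally Euclidean metrics}, Geom. Funct. Anal. 22 (2012); arXiv:1106.1249.

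\bibitem[Bo]{Bo} V. Bour, \emph{Fourth order curvature flows and geometric applications}, arXiv:1012.0342.

\bibitem[CC]{CC} S.-Y. A. Chang and E. Chen, \emph{Some aspects of Ricci flow on the 4-sphere}, arXiv:2109.08208.

\bibitem[CGY1]{CGY1} S.-Y. A. Chang, M. J. Gursky and P. C. Yang, \emph{An equation of Monge--Amp\`ere type in conformal geometry, and four-manifolds of positive Ricci curvature}, Ann. of Math. 155 (2002).

\bibitem[CGY2]{CGY2} S.-Y. A. Chang, M. J. Gursky and P. C. Yang, \emph{A conformally invariant sphere theorem in four dimensions}, Publ. Math. IH\'ES 98 (2003); arXiv:math/0309287.

\bibitem[CGZ]{CGZ} S.-Y. A. Chang, M. J. Gursky and S. Zhang, \emph{A conformally invariant gap theorem characterizing $\CP^2$ via the Ricci flow}, Math. Z. 294 (2020); arXiv:1809.05918.

\bibitem[CQY]{CQY} S.-Y. A. Chang, J. Qing and P. C. Yang, \emph{On a conformal gap and finiteness theorem for a class of four-manifolds}, Geom. Funct. Anal. 17 (2007).

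\bibitem[CGT]{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

\bibitem[CZ]{CZ} B.-L. Chen and X.-P. Zhu, \emph{A conformally invariant classification theorem in four dimensions}, Comm. Anal. Geom. 22 (2014).

\bibitem[De]{De} A. Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. 49 (1983).

\bibitem[GG]{GG} A. R. Gover and M. J. Gursky, \emph{The anti-self-dual deformation complex and a conjecture of Singer}, arXiv:2307.12432.

\bibitem[Gu1]{Gu1} M. J. Gursky, \emph{The Weyl functional, de Rham cohomology, and K\"ahler--Einstein metrics}, Ann. of Math. 148 (1998).

\bibitem[Gu2]{Gu2} M. J. Gursky, \emph{The principal eigenvalue of a conformally invariant differential operator, with an application to semilinear elliptic PDE}, Comm. Math. Phys. 207 (1999).

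\bibitem[Gu3]{Gu3} M. J. Gursky, \emph{Four-manifolds with $\delta W^+=0$ and Einstein constants of the sphere}, Math. Ann. 318 (2000).

\bibitem[Hi]{Hi} N. Hitchin, \emph{K\"ahlerian twistor spaces}, Proc. London Math. Soc. 43 (1981).

\bibitem[Ku]{Ku} N. Kuiper, \emph{On conformally-flat spaces in the large}, Ann. of Math. 50 (1949).

\bibitem[La]{La} M. Lai, \emph{Normalized Weyl energy and the differential topology of four-manifolds}, arXiv:2611.30761.

\bibitem[Ma]{Ma} C. Margerin, \emph{A sharp characterization of the smooth 4-sphere in curvature terms}, Comm. Anal. Geom. 6 (1998).

\bibitem[Ob]{Ob} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971).

\bibitem[St]{St} J. Streets, \emph{Asymptotic curvature decay and removal of singularities of Bach-flat metrics}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem[TV1]{TV1} G. Tian and J. Viaclovsky, \emph{Bach-flat asymptotically locally Euclidean metrics}, Invent. Math. 160 (2005).

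\bibitem[TV2]{TV2} G. Tian and J. Viaclovsky, \emph{Volume growth, curvature decay, and critical metrics}, Comment. Math. Helv. 83 (2008).

\bibitem[Zh]{Zh} S. Zhang, \emph{Some conformally invariant gap theorems for Bach-flat 4-manifolds}, arXiv:1810.05897.

\end{thebibliography}

\end{document}
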